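# Weyl curvature decay and loss-free scattering on the expanding region of Kerr–de Sitter in $H^s$, $s>2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove nonlinear stability of the expanding region of Kerr–de Sitter for vacuum data that are small only in uniformly local $H^s\times H^{s-1}$, for any $s>2$. The Weyl curvature decays at the sharp rate $r^{-3}$, with no a priori assumption on the spacetime. We also solve the problem backwards from conformal infinity and show that Cauchy data and scattering data have equivalent norms, so no derivative is lost in either direction. This proves the scattering conjecture of Hintz and Vasy on the domain of dependence of the data.

## 1. Introduction

We study $\mathrm{Ric}(\tilde g)=\Lambda\tilde g$ in $3+1$ dimensions, normalised so that $\Lambda=3$.

### 1.1 Previous results

Schlue [S] proved that Weyl fields with $H^1$ data decay like $r^{-3}$ in the $L^4$ mean on spheres in an expanding black hole cosmology. His theorem is conditional: it assumes a global double null foliation whose connection coefficients and their derivatives satisfy a list of pointwise bounds.

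The best unconditional results are the following.

- Fournodavlos and Schlue [FS] proved nonlinear stability of the expanding region of Kerr–de Sitter for perturbations small in (possibly weighted) $H^5\times H^4$ on the cylinder. Their estimates for the asymptotic metric lose several derivatives.
- Hintz and Vasy [HV] gave a localised proof and obtained smoothness at the conformal boundary, hence $r^{-3}$ decay of the Weyl tensor. Their data are smooth and small in a weighted Sobolev space of large order. They conjectured the converse: scattering data close to those of Kerr–de Sitter give a solution asymptotic to Kerr–de Sitter at timelike infinity [HV, Conjecture 1.6]. Bernhardt [B] proved an analogue for linear scalar waves.

For closed slices or spatially compact regions, stability and scattering at higher regularity go back to Friedrich [F1, F2]; see also [A, Kam, R, Le]. Cicortas [C] obtained loss-free scattering near de Sitter space in even spatial dimension $n\ge4$, in Sobolev spaces of large order.

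### 1.2 Setting

**Backgrounds.** Let $(\Sigma,e)$ be a Riemannian covering of a closed 3-manifold, and let $M=[0,\rho_0]\times\Sigma$. An object is *periodic* if it is lifted from the compact quotient. A *background* is a smooth periodic Lorentzian metric $\mathring g$ on $M$ such that the slices $\Sigma_\rho$ are spacelike, $\partial_\rho$ is timelike, and $\rho^{-2}\mathring g$ solves the Einstein equations. The function $r=1/\rho$ increases to the future. A ring marks background quantities.

The main example is Kerr–de Sitter, on $\Sigma=\mathbb R_t\times S^2$:
$$\rho^{-2}\mathring g=\varrho^2\Big(\frac{dr^2}{\Delta_r}+\frac{d\theta^2}{\Delta_\theta}\Big)+\frac{\Delta_\theta\sin^2\theta\,(\mathfrak a\,dt-(r^2+\mathfrak a^2)d\varphi)^2-\Delta_r(dt-\mathfrak a\sin^2\theta\,d\varphi)^2}{(1+\mathfrak a^2)^2\varrho^2}.$$
Here $\varrho^2=r^2+\mathfrak a^2\cos^2\theta$, $\Delta_\theta=1+\mathfrak a^2\cos^2\theta$ and $\Delta_r=(r^2+\mathfrak a^2)(1-r^2)-2\mathfrak mr$. The parameters $\mathfrak m,\mathfrak a$ are arbitrary, and $r_0=1/\rho_0$ is any positive radius with $\Delta_r<0$ on $[r_0,\infty)$.

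**Norms.** Fix a periodic atlas on $\Sigma$ and a subordinate periodic partition of unity $\chi_j$. Write $i\sim j$ if charts $i$ and $j$ meet. A *weight* is a sequence $w_j>0$ with $\sup_{i\sim j}w_i/w_j<\infty$. For $1\le p\le\infty$ put
$$\|f\|_\nu=\big\|\,(w_j\|\chi_jf\|_{H^\nu})_j\,\big\|_{\ell^p}.$$
An additional subscript "ul" (uniformly local) means $w=1$, $p=\infty$. We write $C_b^\infty$ for smooth tensors with all derivatives bounded.

**Gauge.** Let $\hat\nabla$ be the connection of $d\rho^2+e$. For a Lorentzian metric $g$ with Weyl tensor $W$, define
$$L=\tfrac12\big(\mathrm{Ric}-\tfrac16Rg\big),\quad J=\operatorname{tr}L,\quad \sigma=\frac{1+|\nabla\rho|^2}{2\rho},\quad d=\rho^{-1}W,\quad V^a=g^{bc}(\Gamma-\hat\Gamma)^a_{bc}.$$
Let $V^\Sigma$ be the $T\Sigma$ component of $V$. We call $g$ *gauged Einstein* if $\tilde g=\rho^{-2}g$ solves the Einstein equations and
$$J=\mathring J,\qquad V^\Sigma=\mathring V^\Sigma. \tag{1.1}$$
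All metrics below lie in a fixed small $C^0$ neighbourhood of $\mathring g$, in which propagation speeds are less than a constant $c$. A *solution* is a gauged Einstein metric in $C_b^\infty(M)$. Its lapse $N$ and shift $X$ are defined by writing the unit normal of the slices as $n=N^{-1}(\partial_\rho-X)$.

**Data.** *Cauchy data* are quadruples $\mathbf c=(\gamma,k,N,X)\in C_b^\infty(\Sigma)$ in which $(\gamma,k)$ satisfies the vacuum constraints. They prescribe, at $\rho=\rho_0$, the fundamental forms of $\tilde g$ and the lapse and shift of $g$.

*Scattering data* are quadruples $\mathbf s=(h,D,\sigma_0,X_0)\in C_b^\infty(\Sigma)$ satisfying the constraints $\operatorname{tr}_hD=0$ and $\operatorname{div}_hD=0$. They prescribe, at $\rho=0$, the induced metric of $g$, the tensor $D=d(n,\cdot,n,\cdot)$, and $\sigma$ and $X$.

The entries $N,X,\sigma_0,X_0$ are free gauge choices and may be given their background values. Define
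$$|\mathbf c|_\nu=\|(\gamma,N,X)-(\mathring\gamma,\mathring N,\mathring X)\|_\nu+\|k-\mathring k\|_{\nu-1},$$
$$|\mathbf s|_\nu=\|(h,\sigma_0,X_0)-(\mathring h,\mathring\sigma_0,\mathring X_0)\|_\nu+\|\mathrm{Ric}(h)-\mathrm{Ric}(\mathring h)\|_{\nu-1}+\|D-\mathring D\|_{\nu-2}.$$
Finally put $\phi=(g,\sigma)$, $\psi=(\hat\nabla\phi,L)$, $\phi'=\phi-\mathring\phi$ and $\psi'=\psi-\mathring\psi$. On $\Sigma_\rho$ define
$$E_\nu(\rho)=\|\phi'\|_\nu+\|\psi'\|_{\nu-1}+\|\partial_\rho\psi'\|_{\nu-2}.$$

### 1.3 Results

**Theorem 1.** *Fix a background and $s>2$. There is $\varepsilon>0$ with the following properties.*

*(a) All Cauchy data with $|\mathbf c|_{s,\mathrm{ul}}<\varepsilon$ are attained by a unique solution on $M$.*

*(b) All scattering data with $|\mathbf s|_{s,\mathrm{ul}}<\varepsilon$ are attained by a unique solution on $M$.*

*(c) In both cases $\tilde g$ is future causally geodesically complete, and the solution induces both kinds of data. For every $\nu\ge s$, every $(w,p)$ and every $\rho\in[0,\rho_0]$,*
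$$|\mathbf c|_\nu\simeq E_\nu(\rho)\simeq|\mathbf s|_\nu,\qquad \|(d-\mathring d)(\rho)\|_{\nu-2}\lesssim|\mathbf c|_\nu . \tag{1.2}$$
*The constants depend only on the background, $s$, $\nu$ and $w$.*

By uniqueness, the maps $\mathbf c\mapsto\mathbf s$ and $\mathbf s\mapsto\mathbf c$ are mutually inverse near the background. Control of $\mathrm{Ric}(h)$ in $H^{\nu-1}$ amounts to control of $h$ in $H^{\nu+1}$ in harmonic coordinates. So the metric at infinity is one derivative smoother than the initial metric.

In the next statement, Weyl tensors of $\tilde g$ are measured in $\tilde g$-orthonormal frames adapted to the slices.

**Corollary 2 (Weyl decay).** *Let the background be Kerr–de Sitter with $\mathfrak m\ne0$, and let $\varepsilon$ be small enough. The solutions of Theorem 1 have the following properties.*

*(i) The $L^2$ mean of the Weyl curvature over each segment $\{r\}\times[t,t+1]\times S^2$ lies between $C^{-1}r^{-3}$ and $Cr^{-3}$.*

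*(ii) If $5/2<s<7/2$, the same holds for its $L^q$ mean over each sphere $S_{r,t}$, where $q=4/(7-2s)$. If $s>7/2$, it holds pointwise.*

*(iii) Let $s>5/2$, and let $F$ be any smooth Weyl field satisfying the Bianchi equations of $\tilde g$. Put $f^a{}_{bcd}=rF^a{}_{bcd}$. Then $\|f(\rho)\|_1\simeq\|f(\rho_0)\|_1$ for all $\rho$, and*
$$\Big(\frac1{|S_{r,t}|}\int_{S_{r,t}}|F|^4\Big)^{1/4}\le \frac C{r^3}\,\|F(\rho_0)\|_{1,\mathrm{ul}} .$$

**Corollary 3 (the Hintz–Vasy conjecture).** *Fix a $t$-invariant background on $\mathbb R\times S^2$ and $\alpha\ge0$. Let $(h,D)$ be given only on $\{t\ge t_0\}$, with $D$ trace-free and divergence-free. Suppose that $(h-\mathring h,D-\mathring D)$ lies in $e^{-\alpha t}H^\infty$ and is small in $H^4_{\rm ul}\times H^1_{\rm ul}$.*

*Then there is a smooth gauged Einstein metric $g$ on $\{t\ge t_0+c\rho\}\subset M$ with data $(h,D)$. All derivatives $\partial_\rho^l(g-\mathring g)$ lie in $e^{-\alpha t}H^\infty$, uniformly for $\rho\in[0,\rho_0]$.*

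In the notation of [HV], one has $t=-\log|x|$, $h=|x|^{-2}g_{(0)}$, $D=-\frac32|x|^{-2}g_{(3)}$ and $R^\alpha H_b^\infty=e^{-\alpha t}H^\infty$. So Corollary 3 gives their conjecture, with smallness needed for only four derivatives, on a region determined by the data.

**What is new.**

1. The smallness needed for stability and $r^{-3}$ decay is lowered from $s=5$ (or $s$ large) to every $s>2$. This is almost one derivative below the $H^1$ curvature regularity of [S]. Local well-posedness in wave coordinates fails at $s=2$ [EL].
2. The two-sided estimate (1.2) identifies the space of scattering data exactly, at every regularity $\nu\ge s$.
3. No decay along the cylinder is required, and any polynomial or exponential decay rate is transmitted exactly in both directions.
4. The backward problem is solved up to timelike infinity.

**Scope.** The data are qualitatively smooth, but only the displayed norms enter $\varepsilon$ and the constants. The endpoint $s=2$ is not treated. We replace the a priori hypotheses of [S] by a condition on the data; we do not construct a double null foliation.

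**Method and credit.** Lemma 4 consists of Friedrich's conformal field equations [F2] and two of Paetz's conformal wave equations [P]. Evolving by the Bach equation is an idea of Anderson [A]. In the gauge (1.1) the conformal factor is the time coordinate, and the equations close for $(g,\sigma,L)\in H^s\times H^s\times H^{s-1}$ without the Weyl tensor as an unknown.

For $s\le5/2$ we also apply the Smith–Tataru theorem to the singular physical equations on rescaled regions $\rho\sim\lambda$. A rescaled use of that theorem also appears in [AIT]. The case $s>5/2$ does not use it.

## 2. A wave system that is regular at infinity

Our conventions are $[\nabla_a,\nabla_b]\omega_c=R_{abc}{}^e\omega_e$ and
$$R_{abce}=W_{abce}+g_{ac}L_{be}-g_{ae}L_{bc}-g_{bc}L_{ae}+g_{be}L_{ac}. \tag{2.1}$$
With $C_{abc}=\nabla_aL_{bc}-\nabla_bL_{ac}$, the Bianchi identities give $\nabla^aL_{ab}=\nabla_bJ$ and $\nabla^eW_{abce}=-C_{abc}$. The Schouten tensor $\tilde L$ of $\tilde g=\rho^{-2}g$ satisfies
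$$\tilde L-\tfrac12\tilde g=L-L_*,\qquad L_*:=\rho^{-1}(\sigma g-\nabla\nabla\rho). \tag{2.2}$$
Thus the Einstein equations are equivalent to $L=L_*$.

**Lemma 4.** *Let $g$ be smooth up to $\rho=0$, with spacelike slices, and let $\rho^{-2}g$ be Einstein. Then $\sigma$ and $d$ are smooth up to $\rho=0$. The tensor $d$ is linear in $C$, with coefficients smooth in $g$. Moreover*
$$\nabla_a\sigma=-L_{ab}\nabla^b\rho,\qquad C_{abc}=-d_{abce}\nabla^e\rho,\qquad\nabla^ed_{abce}=0, \tag{2.3}$$
$$\Box\sigma=-\nabla^aJ\,\nabla_a\rho-J\sigma+\rho|L|^2, \tag{2.4}$$
$$\Box L_{bc}=\nabla_b\nabla_cJ+2W_{abce}L^{ae}+4L_{ba}L^a{}_c-|L|^2g_{bc}. \tag{2.5}$$

*Proof.* We have $\nabla\nabla\rho=\sigma g-\rho L$. Its trace gives $4\sigma=\Box\rho+\rho J$, so $\sigma$ is smooth. Differentiating $2\rho\sigma=1+|\nabla\rho|^2$ gives the first identity in (2.3). The divergence of that identity is (2.4).

Commuting derivatives in $\nabla_a\nabla_b\nabla_c\rho$ and using (2.1) gives $W_{abce}\nabla^e\rho=-\rho C_{abc}$. Contraction with a timelike vector is injective on Weyl tensors, since it determines their electric and magnetic parts. It therefore has a left inverse depending smoothly on $g$. This proves the assertions about $d$ and the second identity in (2.3). The third follows from $\nabla^e(\rho d_{abce})=-C_{abc}$.

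By (2.3), $\nabla^aC_{abc}=-d_{abce}\nabla^a\nabla^e\rho=W_{abce}L^{ae}$. Commuting derivatives also gives
$$\nabla^aC_{abc}=\Box L_{bc}-\nabla_b\nabla_cJ-\mathrm{Ric}_{ba}L^a{}_c-R_{abce}L^{ae}.$$
Inserting (2.1) gives (2.5). ∎

Since $V^0=-\Box\rho=-4\sigma+\rho J$, a gauged Einstein metric satisfies
$$V=Y,\qquad Y:=\mathring V-4(\sigma-\mathring\sigma)\partial_\rho .$$
Write $\hat\Box=g^{ab}\hat\nabla_a\hat\nabla_b$. Recall that $\mathrm{Ric}=-\frac12\hat\Box g+\frac12\mathcal L_Vg+Q$, where $Q$ is a polynomial of degree two in $\hat\nabla g$ with coefficients smooth in $g$. Hence
$$\hat\Box g=\mathcal L_Yg+2Q-4L-2\mathring Jg. \tag{2.6}$$

**The regular system (R)** consists of (2.4), (2.5) and (2.6), with $J$ replaced by $\mathring J$. The unknowns $g,\sigma,L$ are independent, and $W$ is the Weyl tensor of $g$. Every gauged Einstein metric, including $\mathring g$, gives a solution of (R). We call such solutions *exact*.

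Adjoining the derivatives of (2.4) and (2.6) gives
$$\hat\Box\phi=\mathcal P_2(\phi,\psi),\qquad\hat\Box\psi=\mathcal P_1(\phi,\psi)\hat\nabla\psi+\mathcal P_3(\phi,\psi). \tag{2.7}$$
Here $\mathcal P_l$ is a polynomial of degree at most $l$ in $\psi$. Its coefficients are periodic and smooth in $(\rho,x,\phi)$, including at $\rho=0$.

With $\phi$ and $\psi$ regarded as independent, (2.7) is a quasilinear wave system with scalar principal part. The difference between $\hat\nabla\phi$ and the corresponding part of $\psi$ satisfies a homogeneous linear wave equation. So (2.7) with compatible data is equivalent to (R).

The classical theory [K] therefore applies in both time directions. *Reduced data* $(\phi,\partial_\rho\phi,L,\partial_\rho L)\in C_b^\infty$ on a slice give a unique $C_b^\infty$ solution of (R) on a slab, with finite propagation speed. The solution continues as long as $g$ stays close to $\mathring g$ and all the norms $E_{\nu,\rm ul}$ stay bounded.

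**The physical equation (E)** is (2.6) with $\sigma=(1+|\nabla\rho|^2)/(2\rho)$ and $L=L_*$ substituted. It is a quasilinear wave equation for $g$ alone on $\{\rho>0\}$, and every gauged Einstein metric satisfies it.

Conversely, let $g$ solve (E) and put $Z=V-Y$. Then $\mathrm{Ric}=\frac12\mathcal L_Zg+2L_*+\mathring Jg$ and $\operatorname{tr}L_*=\mathring J+Z^0/\rho$. By (2.2),
$$\mathrm{Ric}(\tilde g)-3\tilde g=\mathrm{Ric}-2L_*-(\operatorname{tr}L_*)g=\tfrac12\rho^2\mathcal L_Z\tilde g. \tag{2.8}$$
Choquet-Bruhat's argument now applies. The Bianchi identity turns (2.8) into a homogeneous linear wave equation for $Z$. Where the constraints and $Z=0$ hold on a slice, (2.8) also gives $\partial_\rho Z=0$. So $g$ is gauged Einstein in the domain of dependence of that part of the slice.

## 3. Product estimates

In this section and in Sections 5 and 6, $\Delta_k$ ($k\ge0$) denotes the inhomogeneous Littlewood–Paley projections on $\mathbb R^3$. Put $\|u\|_{C^a_*}=\sup_k2^{ka}\|\Delta_ku\|_{L^\infty}$. Bernstein's inequality gives $L^3\subset C_*^{-1}$ and $L^2\subset C_*^{-2}$.

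**Lemma 5.** *For $\mu>0$ and $l\in\{1,2\}$,*
$$\|fu\|_{H^\mu}\lesssim\|f\|_{L^\infty}\|u\|_{H^\mu}+\|f\|_{H^{\mu+l}}\|u\|_{C_*^{-l}}, \tag{3.1}$$
$$\big\|2^{k\mu}\|[\Delta_k,f]\partial_iu\|_{L^2}\big\|_{\ell^2_k}\lesssim\|\nabla f\|_{L^\infty}\|u\|_{H^\mu}+\|f\|_{H^{\mu+2}}\|u\|_{C_*^{-1}}. \tag{3.2}$$
*For fixed $f\in C_b^\infty$, the left side of (3.2) is $\lesssim\|u\|_{H^\mu}$.*

*Proof.* In Bony's decomposition, $T_fu$ and the remainder are bounded by the first term in (3.1), and $T_uf$ by the second [BCD, §2.8].

For (3.2), split $f=f_<+f_>$ at frequency $2^{k-5}$ and $u=u_<+u_>$ at frequency $2^k$. Note that $\|f_>\|_{L^\infty}\lesssim2^{-k}\|\nabla f\|_{L^\infty}$. The commutator equals
$$[\Delta_k,f_<]\partial_iu-f_>\Delta_k\partial_iu+\Delta_k(f_>\partial_iu_>)+\Delta_k(f_>\partial_iu_<).$$
The first two terms are bounded in $L^2$ by $C\|\nabla f\|_{L^\infty}\sum_{|k'-k|\le3}\|\Delta_{k'}u\|_{L^2}$. The third is bounded by $C\|\nabla f\|_{L^\infty}\|u_>\|_{L^2}$, since $f_>\partial_iu_>=\partial_i(f_>u_>)-u_>\partial_if_>$. The last is bounded by $C2^{2k}\|f_>\|_{L^2}\|u\|_{C_*^{-1}}$. If $f\in C_b^\infty$, the last term is also bounded by $C_m2^{-mk}\|u\|_{L^2}$ for every $m$. Sum in $k$, using $\mu>0$. ∎

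Suppose we are given collections of tensor fields $u_0,u_1,u_2$, with smooth periodic reference values $\mathring u_l$ and differences $u_l'=u_l-\mathring u_l$. For smooth coefficients $c(x,u_0)$, we assign *order* 0 to $c$, order 1 to $cu_1$, and order 2 to $cu_1u_1$ and $cu_2$.

**Lemma 6.** *Suppose $\|u'_l\|_{s-l,\rm ul}\lesssim1$ for $l=0,1,2$, and $u_0$ takes values in a compact set on which the coefficients are smooth. Let $F$ be a sum of terms of order at most $l$, and let $\chi$ be a cutoff in chart $j$. Then for $\nu\ge s$,*
$$\|\chi(F(u)-F(\mathring u))\|_{H^{\nu-l}}\lesssim\sum_{i\sim j}\sum_{l'=0}^2\|\chi_iu'_{l'}\|_{H^{\nu-l'}} .$$

*Proof.* Localise each factor with a larger cutoff. Order 0 is Moser's composition estimate. For $cu_1'$, use (3.1) with $l=1$ and $H^1\subset C_*^{-1}$. For $cu_2'$ and $cu_1'u_1'$, use (3.1) with $l=2$, together with $\|u'_2\|_{L^2}+\|u_1'u_1'\|_{L^2}\lesssim1$ and
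$$\|u_1'u_1'\|_{H^{\nu-2}}\lesssim\|u_1'\|_{L^3}\|u_1'\|_{H^{\nu-1}}.$$
The last bound follows from the fractional Leibniz rule and $H^1\subset L^6$. ∎

Summing over $j$ gives the same estimate in every $(w,p)$ norm.

## 4. Data and constraints

Let $\rho_*=\rho_0$ for Cauchy data and $\rho_*=0$ for scattering data.

**Lemma 7.** *There are local formulas assigning reduced data on $\Sigma_{\rho_*}$ to every quadruple $\mathbf c$ or $\mathbf s$ with small $|\cdot|_{s,\rm ul}$ norm, whether or not it satisfies the constraints. They have the following properties.*

*(i) Every gauged Einstein metric attaining the quadruple has these reduced data.*

*(ii) If the constraints hold on an open set $O\subset\Sigma$, such a metric exists near $\{\rho_*\}\times O$.*

*(iii) $E_\nu(\rho_0)\lesssim|\mathbf c|_\nu$, respectively $E_\nu(0)\lesssim|\mathbf s|_\nu$. The reverse inequalities hold for solutions with small $E_{s,\rm ul}(\rho_*)$.*

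*Proof.* We use a standard fact about wave gauges. On a slice, $g$, its second fundamental form $K$, and $V$ determine $\partial_\rho g$: the form $K$ gives the derivative of the induced metric, and $V$ gives those of the lapse and shift. The formula is affine in $K$, $V$ and the tangential derivatives of $g$. We always take $V=Y$.

*Cauchy data.* Let $u_0=(\gamma,N,X)$. Let $u_1$ consist of $k$ and the first derivatives of $u_0$, and let $u_2$ consist of the first derivatives of $u_1$.

Then $g$ and $\sigma=(1-N^{-2})/(2\rho_0)$ have order 0. The form $K$ is determined algebraically by the data. So $\partial_\rho g$, $\partial_\rho\sigma$ and $L=L_*$ have order at most 1. We obtain $\partial_\rho L$ by differentiating $L_*$ and eliminating $\partial_\rho^2g$ with (E); it has order at most 2. By (2.7), so does the rest of $\partial_\rho\psi$.

This proves (i), and Lemma 6 gives the first inequality in (iii). For the reverse inequality, take $(u_0,u_1,u_2)=(\phi,\psi,\hat\nabla\psi)$. Then $(\gamma,N,X)$ has order 0 and $k$ has order at most 1. For (ii), solve (E) locally and use (2.8).

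*Scattering data.* At $\rho=0$, an Einstein metric has $N=1$, $n=-\nabla\rho$, $W=0$ and $K=-\sigma h$. Let $i,l$ be tangential indices. The Gauss equation, (2.3) and $\operatorname{tr}L=J$ give
$$\begin{gathered}
L_{il}=\mathrm{Ric}(h)_{il}-\tfrac14R(h)h_{il}+\tfrac12\sigma^2h_{il},\qquad L_{ni}=\partial_i\sigma,\qquad n\sigma=L_{nn}=h^{il}L_{il}-J,\\
\nabla_nL_{il}=\nabla_iL_{nl}-D_{il},\qquad\nabla_nL_{in}=\nabla_iL_{nn},\qquad\nabla_nL_{nn}=h^{il}\nabla_nL_{il}-nJ.
\end{gathered} \tag{4.1}$$
With $J=\mathring J$, these formulas determine the reduced data, which proves (i).

Let $u_0=(h,\sigma_0,X_0)$. Let $u_1$ consist of $\mathrm{Ric}(h)$ and the first derivatives of $u_0$, and let $u_2$ consist of $D$ and the first derivatives of $u_1$. Then $\phi$, $\psi$ and $\partial_\rho\psi$ have orders at most 0, 1 and 2. Conversely, (4.1) expresses $\mathrm{Ric}(h)$ and $D$ as terms of order at most 1 and 2 in $(\phi,\psi,\hat\nabla\psi)$. Lemma 6 gives (iii).

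For (ii) we use the local existence theorem at infinity ([F1]; in this form, [FG] and [H, Theorem 1.1]). It states that if $h_3$ is trace-free and divergence-free on $(O,h)$, then near $\{0\}\times O$ there is a smooth metric
$$g_1=-dz^2+h_z,\qquad h_z=h+z^2h_2+z^3h_3+O(z^4),$$
with $z^{-2}g_1$ Einstein. For this metric, with $z$ in place of $\rho$, we have $\sigma=0$ and $L_{il}=\partial_z(h_z)_{il}/(2z)$. So (4.1) gives $D=-\frac32h_3$, and we choose $h_3$ accordingly.

To impose the gauge, we solve the following semilinear wave system for a function $\Omega$ and a map $y$ into $\Sigma$:
$$\Box_{g_1}\Omega=J(g_1)\Omega-\mathring J(\Omega z,y)\Omega^3,\qquad \operatorname{tr}_{\Omega^2g_1}\nabla dy=-\mathring V^\Sigma(\Omega z,y).$$
The left side of the second equation is the tension field of $y$ for the metrics $\Omega^2g_1$ and $e$. The data at $z=0$ are
$$\Omega=1,\qquad\partial_z\Omega=-\sigma_0,\qquad y=\mathrm{id},\qquad\partial_zy=-X_0.$$
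Near $z=0$, the map $(\rho,x)=(\Omega z,y)$ is a diffeomorphism. In these coordinates the two equations say exactly that $g=\Omega^2g_1$ satisfies (1.1). At the boundary $h$ and $D$ are unchanged, $\sigma=-\partial_z\Omega$ and $X=-\partial_zy$. ∎

**Lemma 8.** *Suppose the constraints hold on $O$. A smooth solution of (R) on a slab, with the reduced data of Lemma 7, is exact wherever $\operatorname{dist}(x,\Sigma\setminus O)>c|\rho-\rho_*|$.*

*Proof.* It suffices to consider a compact cone
$$\mathcal K=\{\operatorname{dist}(x,x_1)\le R_1-c|\rho-\rho_*|\}$$
with base in $O$, truncated within the slab and before its tip. By Lemma 7 and uniqueness for (R), the solution is exact in $\mathcal K$ for a short time. Let $\rho_1$ be the furthest time up to which this holds, and suppose it is not the final time. Then $\rho_1>0$.

Solve (E) near $\mathcal K\cap\Sigma_{\rho_1}$ with the data $(g,\partial_\rho g)$ of our solution. By continuity, the constraints and $Z=0$ hold on $\mathcal K\cap\Sigma_{\rho_1}$. So the new metric is gauged Einstein in $\mathcal K$ for a further short time.

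For gauged Einstein metrics, $(g,\partial_\rho g)$ determines the reduced data through (E). Hence the two solutions of (R) have the same reduced data on $\mathcal K\cap\Sigma_{\rho_1}$. They therefore agree in $\mathcal K$ beyond $\rho_1$, a contradiction. ∎

## 5. Energy estimates

In a chart, let $\partial$ be the spacetime gradient and put
$$P=(-g^{00})^{-1}g^{ab}\partial_a\partial_b=-\partial_\rho^2+2b^i\partial_i\partial_\rho+a^{il}\partial_i\partial_l.$$
The matrix $a^{il}$ is uniformly positive, because $\partial_\rho$ is timelike. For $\nu\ge s$ define
$$e_j=\|\chi_j\phi'\|_{L^2}+\|\chi_j\psi'\|_{H^{\nu-1}}+\|\chi_j\partial_\rho\psi'\|_{H^{\nu-2}},\qquad\bar e_j=\sum_{i\sim j}e_i,$$
$$|v|_*=\|v\|_{L^\infty}+\|\partial v\|_{C_*^{-1}},\qquad A_j=\sum_{i\sim j}|\chi_i\psi'|_* .$$
Since $\hat\nabla\phi'$ is part of $\psi'$, we have $\|\chi\phi'\|_{H^\nu}\lesssim\bar e_j$ for cutoffs $\chi$ in chart $j$. Thus $E_\nu\simeq\|(w_je_j)\|_{\ell^p}$.

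**Lemma 9.** *Consider a solution of (R), not necessarily exact, with $E_{s,\rm ul}\le1$ on a slab. For all $\nu\ge s$ and all times $\rho_1,\rho_2$ in the slab,*
$$\|P(\chi_j\psi')\|_{H^{\nu-2}}\lesssim(1+A_j)\bar e_j, \tag{5.1}$$
$$e_j(\rho_2)\lesssim e_j(\rho_1)+\Big|\int_{\rho_1}^{\rho_2}(1+A_j)\bar e_j\,d\rho\Big| . \tag{5.2}$$

*Proof.* Put $\mu=\nu-2$ and subtract the background equation from (2.7). Then $P(\chi_j\psi')$ is a sum of smooth coefficients $c(\rho,x,\phi')$, supported in chart $j$, times one of
$$\phi',\quad\psi',\quad\psi'\psi',\quad\partial\psi',\quad\psi'\psi'\psi',\quad\psi'\partial\psi'.$$
Lemma 6 bounds the first four kinds of term by $C\bar e_j$.

Write each of the last two as $fu$, with $f=c\psi'$ and $u$ a localisation of $\psi'\psi'$ or $\partial\psi'$. Lemma 6 gives $\|f\|_{H^{\mu+1}}+\|u\|_{H^\mu}\lesssim\bar e_j$. Also $\|f\|_{L^\infty}\lesssim A_j$. Finally $\|u\|_{C_*^{-1}}\lesssim1+A_j$, because locally $\|\psi'\psi'\|_{L^3}\lesssim\|\psi'\|^2_{H^1}\lesssim1$. Now (3.1) with $l=1$ gives (5.1).

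For (5.2), extend the coefficients of $P$ from a neighbourhood of $\operatorname{supp}\chi_j$ to $\mathbb R^3$. We do this by adding a cutoff of the perturbation to a fixed $C_b^\infty$ extension of the background coefficients, keeping $a^{il}$ positive. The perturbation has $H^{\mu+2}$ norm $\lesssim\bar e_j$. The spacetime gradient of the coefficients is $\lesssim1+A_j$.

Let $v=\chi_j\psi'$, $v_k=\Delta_kv$, and
$$\mathcal E_k^2=\int\big(|\partial_\rho v_k|^2+a^{il}\partial_iv_k\partial_lv_k+|v_k|^2\big)\,dx.$$
Integration by parts gives $|\partial_\rho\mathcal E_k|\lesssim(1+A_j)\mathcal E_k+\|Pv_k\|_{L^2}$. Moreover
$$Pv_k=\Delta_kPv-2[\Delta_k,b^i]\partial_i\partial_\rho v-[\Delta_k,a^{il}]\partial_i\partial_lv .$$
By (5.1) and Lemma 5 with $u=\partial v$, the $\ell^2_k$ norm of $2^{k\mu}\|Pv_k\|_{L^2}$ is $\lesssim(1+A_j)\bar e_j$. Integrating in $\rho$ and summing in $k$ bounds the last two terms of $e_j$. The first term is bounded by integrating $\partial_\rho\phi'$, which is part of $\psi'$. ∎

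## 6. A Strichartz estimate up to infinity

For $s>5/2$, Sobolev embedding gives $A_j\lesssim E_{s,\rm ul}$, and this section is not needed. Here we assume $2<s<5/2$, and put $\mu=s-2$ and $\delta=\mu/2$.

We use the following theorem of Smith and Tataru [ST, Definition 1.1 and Theorem 1.2]. As usual, the unknown may be vector-valued provided the principal part is scalar; see [AIT, §1.2].

**Theorem (Smith–Tataru).** *On $\mathbb R^{1+3}$ consider*
$$G^{ab}(U)\partial_a\partial_bU=q^{ab}(U)(\partial_aU,\partial_bU).$$
*Assume that $G$ is Lorentzian with $G^{00}=-1$, and that $G$, $G^{-1}$ and $q$ are smooth and bounded with all derivatives. For each $R$ there are $T,C>0$ with the following property. Data of $H^s\times H^{s-1}$ norm at most $R$ have a solution on $[-T,T]$ with $\partial U\in L^2L^\infty$. Moreover, for every $\tau_1\in[-T,T]$, solutions of $G^{ab}(U)\partial_a\partial_bv=0$ satisfy*
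$$\|\langle D_x\rangle^{\delta-1}\partial v\|_{L^2L^\infty}\le C\|(v,\partial_0v)(\tau_1)\|_{H^{\mu+1}\times H^\mu}. \tag{6.1}$$

Since $\partial U\in L^1L^\infty$, smooth compactly supported data give smooth solutions.

**Lemma 10.** *Consider an exact solution on $\mathcal J\times\Sigma$, where $\mathcal J\subset[0,\rho_0]$ is an interval, with $E_{s,\rm ul}\le1$. For smooth $v$ supported in $\mathcal J\times\operatorname{supp}\chi_j$, put*
$$\mathcal N(v)=\|v\|_{L^\infty H^{\mu+1}}+\|\partial_\rho v\|_{L^\infty H^\mu}+\|Pv\|_{L^1H^\mu}.$$
*Then for every interval $I\subset\mathcal J$,*
$$\int_I|v|_*\,d\rho\le C|I|^{1/4}\mathcal N(v),$$
*where $C$ depends only on the background and $s$.*

*Proof. Step 1: rescaling.* Fix a large constant $K_0$. For dyadic $\lambda\le\rho_0/K_0$, let $I_\lambda=\mathcal J\cap[K_0\lambda,2K_0\lambda]$. These intervals cover $\mathcal J\setminus\{0\}$.

In coordinates $\xi=(\rho,x)$, equation (E) has the form
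$$Pg=\sum_{m+l\le2}\rho^{-m}c_{ml}(\xi,g)(\partial g)^l$$
with smooth $c_{ml}$. Indeed, $\sigma$ has the form $\rho^{-1}c$, while $\partial\sigma$ and $L_*$ have the form $\rho^{-2}c+\rho^{-1}c\,\partial g$.

Put $\xi=(\lambda\tau,\lambda y)$ and $g_\lambda(\tau,y)=g(\xi)$, componentwise. Let $P_\lambda=\lambda^2P$, written in the variables $(\tau,y)$. Then
$$P_\lambda g_\lambda=\sum_{m+l\le2}\lambda^{2-m-l}\tau^{-m}c_{ml}(\xi,g_\lambda)(\partial g_\lambda)^l,\qquad\tau\in[K_0,2K_0].$$

Adjoin $\tau$, $\xi$ and $\lambda$ as further unknowns, so that $U=(g_\lambda,\tau,\xi,\lambda)$. The new unknowns are affine functions, so $P_\lambda$ annihilates them. Multiply the term of degree $l$ by $(\partial_\tau\tau)^{2-l}=1$. The result is an autonomous system of Smith–Tataru form for $U$, and the system does not depend on $\lambda$.

The values of $U$ lie in a fixed compact set. We modify the coefficients outside a neighbourhood of this set so that the global hypotheses of the theorem hold. By periodicity, only finitely many systems arise.

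*Step 2: local estimates.* For $\beta\in\mathbb Z^3$, take translates $\zeta^1_\beta,\zeta^2_\beta,\zeta^3_\beta$ of fixed cutoffs with $\sum_\beta\zeta_\beta^1=1$. We require each cutoff to equal 1 near a ball containing the support of the previous one. Consider only those $\beta$ for which $\operatorname{supp}\zeta^1_\beta$ meets $\lambda^{-1}\operatorname{supp}\chi_j$. For $K_0$ large, all these cutoffs are supported well inside the rescaled chart.

Since $s-1<3/2$, multiplication by $\zeta^3_\beta$ maps $\dot H^{s-1}$ to $H^{s-1}$. Therefore $\|\zeta_\beta^3\partial g_\lambda\|_{H^{s-1}}\lesssim\lambda^{s-3/2}$. Also $g_\lambda$ is bounded. So at any time $\tau_1\in\lambda^{-1}I_\lambda$, the data $\zeta^3_\beta(U,\partial_\tau U)$ are uniformly bounded in $H^s\times H^{s-1}$.

Apply the Smith–Tataru theorem to these data. By finite propagation speed, the resulting solution equals $U$ near $\operatorname{supp}\zeta_\beta^2$ for a uniform time $T$.

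Let $v_\lambda(\tau,y)=v(\xi)$. Let $c_\beta$ be the mean of $v_\lambda(\tau_1)$ over the ball containing $\operatorname{supp}\zeta_\beta^2$. Apply (6.1) and Duhamel's formula to $\zeta^2_\beta(v_\lambda-c_\beta)$, on the time interval $[\tau_1,\tau_1+T]\cap\lambda^{-1}I_\lambda$.

The coefficients of $P_\lambda$ are locally bounded in $H^s$, so they are multipliers on $H^\mu$. Poincaré's inequality and integration in $\tau$ bound $v_\lambda-c_\beta$ on the ball in terms of $\partial v_\lambda$. We obtain
$$\|\zeta^1_\beta\partial v_\lambda\|_{L^2C_*^{\delta-1}}\lesssim\|\zeta_\beta^3\partial v_\lambda(\tau_1)\|_{H^\mu}+\|\zeta^3_\beta\partial v_\lambda\|_{L^1H^\mu}+\|\zeta^3_\beta P_\lambda v_\lambda\|_{L^1H^\mu}.$$

*Step 3: summation in space.* Recall the standard localisation inequalities
$$\|f\|_{C_*^{\delta-1}}\lesssim\sup_\beta\|\zeta^1_\beta f\|_{C_*^{\delta-1}},\qquad\sum_\beta\|\zeta^3_\beta f\|_{H^\mu}^2\lesssim\|f\|^2_{H^\mu}.$$
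Square-sum the local estimates in $\beta$, using Minkowski's inequality. Then sum over the boundedly many time intervals of length $T$. On $\lambda^{-1}I_\lambda$ this gives
$$\|\partial v_\lambda\|_{L^2C_*^{\delta-1}}\lesssim\|\partial v_\lambda\|_{L^\infty H^\mu}+\|P_\lambda v_\lambda\|_{L^1H^\mu}\lesssim\lambda^{-1/2}\mathcal N(v). \tag{6.2}$$
The last step uses $\|f(\lambda\,\cdot)\|_{H^\mu}\le\lambda^{-3/2}\|f\|_{H^\mu}$ for $\lambda\le1$.

*Step 4: summation in frequency and scale.* Put
$$m_k=\|\Delta_kv\|_{L^\infty}+2^{-k}\|\Delta_k\partial v\|_{L^\infty},$$
so that $|v|_*\le\sum_km_k$. For $2^k\lambda\ge2$, scaling (6.2) back gives
$$\|m_k\|_{L^2(I_\lambda)}\lesssim(2^k\lambda)^{-\delta}\mathcal N(v).$$
For $2^k\lambda<2$, Bernstein's inequality gives
$$\|m_k\|_{L^2(I_\lambda)}\lesssim\lambda^{1/2}2^{k(1/2-\mu)}\mathcal N(v).$$
Summing in $k$, we find $\big\||v|_*\big\|_{L^2(I_\lambda)}\lesssim\mathcal N(v)$, uniformly in $\lambda$. By Cauchy–Schwarz,
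$$\int_I|v|_*\,d\rho\lesssim\sum_\lambda\min(|I|,\lambda)^{1/2}\,\mathcal N(v)\lesssim|I|^{1/4}\mathcal N(v).\qquad∎$$

## 7. Proofs of the main results

**Proposition 11.** *Take reduced data in $C_b^\infty$ with $E_{s,\rm ul}(\rho_*)$ sufficiently small. Suppose that either $s>5/2$, or $s>2$ and the data come from a quadruple satisfying the constraints on all of $\Sigma$. Then (R) has a solution in $C_b^\infty(M)$. For all $\nu\ge s$, all $(w,p)$ and all $\rho_1,\rho_2\in[0,\rho_0]$,*
$$E_\nu(\rho_2)\lesssim E_\nu(\rho_1). \tag{7.1}$$

*Proof.* If $s=5/2$, replace $s$ by $9/4$. Consider a closed slab starting at $\rho_*$ on which the solution exists and
$$E_{s,\rm ul}\le\varepsilon_1,\qquad\sup_j\int A_j\,d\rho\le1. \tag{7.2}$$
We claim that for every subinterval $I$,
$$\sup_j\int_IA_j\,d\rho\le C\varepsilon_1|I|^{1/4}. \tag{7.3}$$
For $s>5/2$ this follows from Sobolev embedding. For $s<5/2$, the solution is exact by Lemma 8. By (5.1) and (7.2), $\mathcal N(\chi_i\psi')\lesssim\varepsilon_1$, so Lemma 10 gives (7.3). Fix $\varepsilon_1$ so small that (7.3) improves the second bound in (7.2) to $1/2$, and that the first bound keeps $g$ inside our $C^0$ neighbourhood.

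Now fix $\nu$ and $(w,p)$. Put $e_j^*=\sup_Ie_j$; this is a bounded sequence. Let $\mathsf T$ be the operator $(\mathsf Te)_j=\sum_{i\sim j}e_i$. It preserves positivity, and it is bounded on $\ell^\infty$ and on weighted $\ell^p$. For any $\rho_1\in I$, (5.2) and (7.3) give
$$e^*\le Ce(\rho_1)+\eta\,\mathsf Te^*,\qquad\eta=C_\nu|I|^{1/4}.$$
Choose $|I|$ so small that $\eta\mathsf T$ has norm at most $1/2$ on both spaces. Iterating in $\ell^\infty$ gives $e^*\le C\sum_{m\ge0}(\eta\mathsf T)^me(\rho_1)$. Taking weighted norms gives $\sup_IE_\nu\lesssim E_\nu(\rho_1)$. A bounded number of such intervals covers the slab, so (7.1) holds there.

With $\nu=s$ and the uniformly local norm, (7.1) improves the first bound in (7.2) when the data are small enough. With larger $\nu$, it bounds all higher norms. The quantities in (7.2) depend continuously on the endpoint of the slab, since the solution is in $C_b^\infty$. The continuation criterion of Section 2 now extends the solution and (7.2) to all of $M$. ∎

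**Proof of Theorem 1.** Lemma 7 gives small reduced data, and Proposition 11 solves (R) on $M$. By Lemma 8 the solution is exact, and it attains the data by Lemma 7. Uniqueness follows from Lemma 7(i) and uniqueness for (R). This proves (a) and (b).

The induced tensor $D$ is trace-free because $d$ is a Weyl tensor. It is divergence-free by $\nabla^ed_{abce}=0$, because the second fundamental form of $\Sigma_0$ is pure trace.

The equivalences in (1.2) follow from (7.1) and Lemma 7(iii), applied at both ends. By Lemma 4, $d$ has order at most 2 in $(\phi,\psi,\hat\nabla\psi)$. So Lemma 6 gives the bound on $d-\mathring d$.

For completeness, the transformation law of the Schouten tensor gives
$$\tilde\nabla\tilde\nabla r=rL+\tfrac r2\big(|\nabla\rho|_g^2-1\big)\tilde g.$$
Along a future-directed causal geodesic of $\tilde g$ with tangent $u$, we have $|L(u,u)|\lesssim\dot\rho^2=\dot r^2r^{-4}$. Hence
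$$\frac{d(\dot r^2)}{dr}=2\ddot r\le C(\dot r^2r^{-3}+r).$$
Gronwall's inequality gives $\dot r\le C'r$. Every future-inextendible causal curve has $r\to\infty$, because $\Sigma$ is complete and speeds are bounded. So the affine parameter is unbounded. ∎

**Proof of Corollary 2.** The Weyl tensor with one index raised is conformally invariant. So its components in a $\tilde g$-orthonormal frame are $r^{-3}$ times those of $d$ in the corresponding $g$-orthonormal frame. The same relation holds between $F$ and $f$.

For Kerr–de Sitter, the only nonzero Weyl scalar in a principal null frame is $-\mathfrak m(r-i\mathfrak a\cos\theta)^{-3}$. Thus $|\mathring d|$ is bounded above and below by positive constants on $M$. By (1.2), $\|d-\mathring d\|_{s-2,\rm ul}\lesssim\varepsilon$, which gives (i).

Part (ii) follows from the trace theorem and the embedding $H^{s-5/2}(S^2)\subset L^q(S^2)$. For $s>7/2$, use $H^{s-2}\subset L^\infty$ instead.

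For (iii), conformal covariance shows that $f$ satisfies the Bianchi equations of $g$. Differentiating them gives a linear equation $\Box f=\mathrm{Riem}*f$. Hence
$$|\hat\Box f|\lesssim(1+|\psi|)|\hat\nabla f|+(1+|\psi|^2+|\hat\nabla\psi|)|f|.$$
For $s>5/2$, $\psi$ is bounded, and $\hat\nabla\psi$ is bounded in uniformly local $L^3$. Since $H^1\subset L^6$, the standard $H^1\times L^2$ energy estimate holds in both time directions. By linearity and finite propagation speed, it holds in every $(w,p)$ norm.

The Bianchi equations also give $\|\partial_\rho f\|_0\lesssim\|f\|_1$. Therefore $\|f(\rho)\|_1\simeq\|f(\rho_0)\|_1$. The trace embedding $H^1\to L^4(S^2)$ gives the stated inequality. ∎

**Proof of Corollary 3.** Extend $h-\mathring h$ and $D-\mathring D$ to $\Sigma$, with support in $\{t\ge t_0-1\}$, using Seeley's extension operator and a cutoff. This extension is bounded in all the relevant Sobolev norms. The constraints need not hold for $t<t_0$. Give $\sigma_0$ and $X_0$ their background values.

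By Lemma 6, $|\mathbf s|_{3,\rm ul}$ is small. Moreover $|\mathbf s|_\nu<\infty$ for all $\nu$ when $p=2$ and $w_j=e^{\alpha t_j}$, where $t_j$ is a value of $t$ in chart $j$.

Apply Lemma 7 and Proposition 11 with $s=3$. This case does not require the constraints, so we obtain a solution of (R) on $M$. By Lemma 8 it is exact on $\{t>t_0+c\rho\}$, and by continuity on the closure of that set.

By (7.1), $\phi'$, $\psi'$ and $\partial_\rho\psi'$ are bounded in $e^{-\alpha t}H^\nu$ for every $\nu$, uniformly in $\rho$. Differentiating (2.7) in $\rho$ gives the same bounds for all higher $\rho$-derivatives. ∎
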